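# The Donaldson–Uhlenbeck compactification on a compact Kähler manifold is a complex space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buchdahl, Teleman and Toma conjectured that on a compact Kähler manifold the complex structure of the moduli space of stable bundles extends to a natural compactification, which for surfaces is the Donaldson–Uhlenbeck compactification. We prove this in every dimension and rank, with moduli spaces given their reduced structure. We also prove that polystable reflexive sheaves with fixed rank and $c_1$, and with $c_2\cdot\omega^{n-2}$ bounded above, form a bounded family.

## 1. Results

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$. Stability means slope stability. An *ideal bundle* is a pair $p=(E,C)$, where $E$ is a reflexive sheaf and $C$ is an effective cycle of codimension 2. Put $Z(p)=\operatorname{Sing}E\cup|C|$.

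Fix a rank $r$, a line bundle $\mathcal D$ and a class $c\in H^4(X,\mathbb Q)$. Let $\widehat M$ be the set of isomorphism classes of ideal bundles such that $E$ is polystable of rank $r$, $\det E\cong\mathcal D$ and $\mathrm{ch}_2(E)-[C]=c$. Let $M\subset M^{\rm pst}\subset\widehat M$ be the sets of stable and of polystable vector bundles, with $C=0$.

By Bando–Siu [BS], $E$ has a Hermitian–Einstein connection $A$ off $\operatorname{Sing}E$ with $L^2$ curvature. Put
$$\Theta(p)=\operatorname{tr}(F_A\wedge F_A)+8\pi^2[C].$$
This current is closed: its boundary is a flat current of dimension $2n-5$ supported on $\operatorname{Sing}E$, so it vanishes [Fe, 4.1.20]. Since $H^4(X)=H^4(X\setminus \operatorname{Sing}E)$, it represents $-8\pi^2c$.

We give $\widehat M$ the Uhlenbeck topology, in which $p_i\to p$ means:

* **(U1)** Each compact subset of $X\setminus Z(p)$ eventually misses $Z(p_i)$, and on it $A_i\to A$ smoothly after unitary identifications.
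* **(U2)** $\Theta(p_i)\to\Theta(p)$ weakly.

If $E$ is semistable and $G$ is the graded sheaf of a Jordan–Hölder filtration by saturated subsheaves, put $\operatorname{gr}(E,C)=(G^{**},C+[G^{**}/G])$. The brackets denote the codimension 2 cycle. This does not depend on the filtration [BTT1, Appendix].

**Theorem A.**

1. The space $\widehat M$ is compact and metrizable. It has a canonical structure of reduced complex space in which $M^{\rm pst}$ and $M$ are Zariski open, and which induces on $M$ its usual reduced complex structure.
2. Let $\mathcal G$ be a flat family of semistable torsion-free sheaves with invariants $(r,\mathcal D,c)$ over a weakly normal space. Then $s\mapsto\operatorname{gr}(\mathcal G_s^{**},[\mathcal G_s^{**}/\mathcal G_s])$ is a holomorphic map to $\widehat M$.
3. The closures in $\widehat M$ of the moduli spaces of stable and of polystable structures on a fixed smooth bundle are compact analytic subsets. In particular, the Donaldson–Uhlenbeck compactification on any compact Kähler surface is a complex space.

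**Theorem B.**

1. The polystable reflexive sheaves with given rank and $c_1\in H^2(X,\mathbb Z)$, and with $\int c_2\wedge\omega^{n-2}$ at most a given constant, all occur in one flat family over a compact subset of its base.
2. If $(E_i,C_i)\to(E_\infty,C_\infty)$ in $\widehat M$, then along a subsequence there are a flat family $\mathcal G$ and points $s_i\to s_\infty$ of its base such that $\mathcal G_{s_i}\cong E_i$, and $\mathcal G_{s_\infty}\cong E_\infty$ outside codimension 2.

Theorem A proves Conjecture 1 of [BTT2], and its surface case [Zh, Conjecture 6.1], for reduced structures. As in [GSTW], we make no claim about extending nilpotents of $\mathcal O_M$.

**Previous results.** For projective $X$ with an integral polarization, the complex structure is due to Li [Li] for surfaces and to Greb–Sibley–Toma–Wentworth [GSTW] in all dimensions. The latter extends the weak normalization of $M$. Both use Quot schemes and restriction to ample curves.

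For Kähler $X$, Chen–Wentworth [CW], building on Tian [Ti], compactified the space of smooth connections as a topological space. On surfaces, [BTT1] proves a continuity theorem for families. Zhou [Zh] recently proved flat convergence and boundedness on Kähler surfaces, in a form that covers Theorem B for $n=2$, and lists the complex structure as open. To my knowledge, outside the projective setting, the complex structure is new for all $n\ge2$, and Theorem B and the compactness of all of $\widehat M$ are new for $n\geq3$.

**Method.** We replace ample curves by jumping lines in small polydiscs. A residue formula expresses the jumping divisor through a cocycle with values in a central extension of $GL_r(\mathcal O)$ by $\Omega^2$. This lets us continue the cocycle towards the bubbling set, holomorphically in its values far from that set. The continuation is a compact operation, which forces finite dimensionality. The same divisors give functions that separate points.

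Scales come from Barlet [Ba], and the compactness principle from Douady and Forster–Knorr. The central extension is given by the Polyakov–Wiegmann cocycle. The trace computation in §3 is a form of the Widom–Malgrange formula. The use of discs in (2.1) is as in [CS], and Lemma 13 is analogous to results of [BuS].

## 2. Scales and nets

Let $Z$ be an analytic set of codimension at least 2. A *polydisc* $P$ is an open polydisc in a chart that extends past $\bar P$. Its distinguished boundary is $bP$. A *scale* is a polydisc
$$D=\{|z|<2,\ |w|<2\}\times T,$$
with coordinate $t$ on $T$. Put $U_1=D\cap\{|z|>1\}$, $U_2=D\cap\{|w|>1\}$ and $U=U_1\cup U_2$. The scale is *adapted* to $Z$ if $\bar U\cap Z=\emptyset$. Then $Z\cap D\to T$ is finite.

Every point is the centre of arbitrarily small adapted scales. In an adapted scale, for $j=1,2$:

**(2.1)** *Each $y\in D\setminus Z$ lies in a polydisc $P$ with $\bar P\subset D\setminus Z$ and $bP\subset U_j$.*

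Indeed, for $j=1$ and $y\notin U_1$, thicken the disc $\{w=w(y)+\lambda(z-z(y)),\ |z|\le3/2,\ t=t(y)\}$, with $\lambda$ small and generic.

### Frames

Let $V$ be a bounded pseudoconvex domain. Let $R$ be the canonical $L^2$ solution operator for $\bar\partial$ on $V$, which is bounded by Hörmander's theorem.

**Lemma 1.** Let $\sigma$ be a smooth frame of a holomorphic bundle on $V$, with $\bar\partial\sigma=\sigma\alpha$ and $\|\alpha\|_\infty$ small. Put $u=(1+R\alpha)^{-1}1$. Then $\sigma u$ is holomorphic. Moreover $u\in L^2$ depends holomorphically on $\alpha$, and $u\to1$ locally uniformly as $\alpha\to0$.

*Proof.* Put $v=\bar\partial u+\alpha u$. From $\bar\partial R+R\bar\partial=1$ and $\bar\partial\alpha=-\alpha\wedge\alpha$ we get $v=R\bar\partial(\alpha u)=-R(\alpha\wedge v)$. So $v=0$. The rest follows from the Neumann series and interior elliptic estimates. ∎

Call a Laurent series *negative* if it involves only monomials $z^jw^k$ with $j,k<0$. Holomorphic frames $e_1,e_2$ on $U_1,U_2$, with $e_2=e_1g$, are *normal* if $g-1$ is negative and $g$ is invertible on $\{|z|>1,|w|>1\}\times T$.

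Let $\mathbb W$ be the Banach algebra of matrix Laurent series converging absolutely on $1\le|z|,|w|\le2$. For $g$ in a small ball $\mathcal W$ about $1\in\mathbb W$, there are $u_1,u_2$ near 1 such that $u_1^{-1}gu_2-1$ is negative and small. Here $u_1$ has no negative powers of $w$, and $u_2$ has none of $z$. They depend holomorphically on $g$ and equal 1 at $g=1$. This is the implicit function theorem, since $(\dot u_1,\dot u_2)\mapsto\dot u_2-\dot u_1$ is a split surjection onto a complement of the negative series. Replacing $e_j$ by $e_ju_j$ is called *normalizing*.

Let $E$ be reflexive and locally free off $Z$. An adapted scale is *good* for $E$ if $E$ has frames near $\bar U_1,\bar U_2$ whose transition lies in $\mathcal W$ for all $t\in\bar T$. Every adapted scale becomes good after shrinking $T$. Indeed, the reflexive hull of $E|_{t=0}$ is free, and its frame extends from $\bar U_j\cap\{t=0\}$ by Cartan's Theorem B.

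### Patching

Fix finitely many adapted scales $D_\alpha$ and open sets $D'_\alpha\Subset D_\alpha$ covering $X$. Consider a sheaf of sets on $X\setminus Z$ with the following properties.

* **(E)** Every section near $\bar U^\alpha$ agrees on $U^\alpha$ with a section on $D_\alpha\setminus Z$.
* **(I)** Two sections near a closed polydisc $\bar P$ that agree near $bP$ agree on $P$.

**Lemma 2.** There is a compact set $K\subset X\setminus Z$, independent of the sheaf, such that every section near $K$ agrees on some nonempty open subset of $K$ with a section on $X\setminus Z$.

*Proof.* Cover $X$ by finitely many adapted scales $D_\gamma$ so small that $\bar D_\gamma\subset D_\alpha$ whenever $D_\gamma$ meets $D'_\alpha$. For each such pair, cover $\bar U^\gamma$ by finitely many polydiscs given by (2.1) for $D_\alpha$. Let $K$ contain their closures and all the $\bar U^\alpha$.

Let $\sigma$ be a section near $K$, with extensions $\sigma_\alpha$ given by (E). By (I), $\sigma_\alpha=\sigma$ on $U^\gamma$. If $D_\gamma$ meets $D'_\alpha\cap D'_\beta$, then $\sigma_\alpha=\sigma_\beta$ on $U^\gamma$, and hence on $D_\gamma\setminus Z$ by (I) and (2.1). So the $\sigma_\alpha|_{D'_\alpha\setminus Z}$ glue. ∎

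Enlarge $K$ so that it is connected and contains cycles generating $H_2(X,\mathbb R)$. The Hartogs–Levi theorem extends holomorphic and meromorphic functions from $U^\alpha$ to $D_\alpha$. Apply it to coordinates of sections and to Plücker ratios. Lemma 2 then gives:

**(2.2)** *Let $\Omega\supset K$ be connected and open, and let $E$ be reflexive on $X$ and locally free on $\Omega$. Then sections of $E|_\Omega$ extend to $X$, and subbundles of $E|_\Omega$ extend to saturated subsheaves of $E$.*

### Nets

By (2.1) there are finitely many polydiscs $P'_\nu\Subset P_\nu$ such that $\bar P_\nu\cap Z=\emptyset$, the set $\Omega=\bigcup P'_\nu$ is connected, and
$$bP_\nu\subset K\subset\Omega .$$
We call this a *net*. Choose finitely many compact sets $B$, each labelled by a pair $(\mu,\nu)$, of two kinds:

* closed boxes in $bP_\nu\cap P_\mu$, whose relative interiors cover each $bP_\nu$;
* closed balls in $P_\mu\cap P_\nu$, whose interiors cover each $\bar P'_\mu\cap\bar P'_\nu$.

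Let $V$ be a holomorphic bundle near $\bigcup\bar P_\nu$, and let $d\ge n+2$. Let $C^0_d(V)$ be the Hilbert space of tuples $(u_\nu)$, where $u_\nu$ is holomorphic on $P_\nu$ with boundary values in the Sobolev space $H^d(bP_\nu)$. Put $C^1_d(V)=\bigoplus_BH^d(B,V)$ and $(\delta u)_B=(u_\nu-u_\mu)|_B$. Multiplication is continuous in these norms.

**Lemma 3.** The operator $\delta$ has closed range and finite-dimensional kernel.

*Proof.* The boxes give $\|u\|\lesssim\|\delta u\|+\sum_B\|u_\mu\|_{H^d(B)}$. Each map $u_\mu\mapsto u_\mu|_B$ is compact, because $B\Subset P_\mu$. ∎

## 3. Jumping divisors

Let $(E,C)$ be an ideal bundle, let $D$ be adapted to $Z(E,C)$, and let $e_1,e_2$ be normal frames. Use $g$ to glue $E$ to trivial bundles on $\{|z|>1\}\times\mathbb P^1\times T$ and $\mathbb P^1\times\{|w|>1\}\times T$. This gives a sheaf $\tilde E$ on $\mathbb P^1\times\mathbb P^1\times T$.

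Let $\pi$ be the projection that forgets $w$. Let $T^\circ$ be the complement of the image of $\operatorname{Sing}E$ in $T$. It is Zariski open and dense.

Over $\mathbb C\times T^\circ$, the complex $R\pi_*\tilde E(0,-1)$ is locally a square matrix, invertible for $|z|>1$. Its determinant has the same divisor as a unique polynomial $\tau_1(z,t)$, monic in $z$. The coefficients are bounded, so they extend holomorphically to $T$. Define $\tau_2(w,t)$ symmetrically. For $l\ge0$ put
$$m_l(t)=\sum_{\tau_1(z,t)=0}z^l+\sum_{(z,w,t)\in C}z^l,$$
counting multiplicities. This is holomorphic in $t$.

**Lemma 4.** The frames $\tau_je_j$ and $\tau_je_j^*$ extend to sections of $E$ and $E^*$ on $D$. In particular, $e_j$ extends to a frame on $D\setminus\{\tau_j=0\}$.

*Proof.* Over $\mathbb C\times T^\circ$ there is an exact sequence
$$0\to\pi_*\tilde E\to\tilde E|_{w=\infty}\to R^1\pi_*\tilde E(0,-1),$$
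and $\tau_1$ kills the last term. Hence $\tau_1e_2|_{w=\infty}$ lifts uniquely. The lift equals $\tau_1e_1$ for $|z|>1$. It extends across $T\setminus T^\circ$ by Cauchy's formula in $z$, since $E|_D$ is the kernel of a map of free sheaves. By Serre duality, $E^*$ has the same polynomial $\tau_1$. ∎

### Lifted frames

Now suppose that $E$ is polystable, with its Hermitian–Einstein metric. A *potential* is a local $(2,1)$-current $H$, smooth off $Z(E,C)$, with $\bar\partial H=\Theta(E,C)$.

For a holomorphic frame $e$ with connection matrix $a_e$, put $cs(e)=\operatorname{tr}(a_e\wedge\bar\partial a_e)$. Then $\bar\partial\, cs(e)=\operatorname{tr}(F\wedge F)$, and
$$cs(eg)-cs(e)=\bar\partial\operatorname{tr}(a_e\wedge dg\,g^{-1}).$$
A *lifted frame* is a pair $(e,b)$, where $b$ is a smooth $(2,0)$-form with $\bar\partial b=cs(e)-H$. Lifted frames exist locally off $Z(E,C)$. The *transition* from $(e,b)$ to $(eg,b')$ is $(g,\varpi)$, where
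$$\varpi=b'-b-\operatorname{tr}(a_e\wedge dg\,g^{-1}).$$
The form $\varpi$ is holomorphic. From $a_{eg}=g^{-1}a_eg+g^{-1}dg$, transitions compose by the rule
$$(g,\varpi)(g',\varpi')=\big(gg',\ \varpi+\varpi'+\operatorname{tr}(g^{-1}dg\wedge dg'\,g'^{-1})\big).\tag{3.1}$$
The metric does not appear in this rule.

**Proposition 5 (residue formula).** Let $H$ be a potential on $D$. Let $(g,\varpi)$ be the transition between lifts $(e_1,b_1)$ and $(e_2,b_2)$ of normal frames. With $\mathbb T=\{|z|=|w|=3/2\}$,
$$m_l(t)=-\frac1{8\pi^2}\int_{\mathbb T\times\{t\}}z^l\varpi .$$
This also holds if $C$ has real coefficients.

*Proof.* By continuity we may work near a general $t$, where $C$ is a union of graphs and $E$ has a frame $f$ on the whole bidisc. Write $e_j=fh_j$, so that $h_2=h_1g$. Put $\theta=h_1^{-1}dh_1$ and $\gamma=dg\,g^{-1}$.

The current $H'=H-cs(f)$ satisfies $\bar\partial H'=8\pi^2[C]$. The forms $\beta_j=b_j-\operatorname{tr}(a_f\wedge dh_j\,h_j^{-1})$ satisfy $\bar\partial\beta_j=-H'$ on $U_j$. By (3.1),
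$$\varpi=\beta_2-\beta_1-\operatorname{tr}(\theta\wedge\gamma).$$
Apply Stokes' theorem on the bidisc $\Delta^2$ of radius $3/2$, and then on its two boundary faces:
$$8\pi^2\sum_Cz^l=\int_{\partial\Delta^2}z^lH'=\int_{\mathbb T}z^l(\beta_1-\beta_2).$$
It remains to show that
$$\int_{\mathbb T}z^l\operatorname{tr}(\theta\wedge\gamma)=8\pi^2\sum_{\tau_1=0}z^l.\tag{3.2}$$

Let $P_-$ be the projection of $L^2(\{|w|=3/2\})^r$ onto the span $H_-$ of the negative powers of $w$. The Fredholm family $\mathcal T(z)=P_-h_2:H_-\to H_-$ is a Čech complex for $R\pi_*\tilde E(0,-1)$. The operator argument principle [GS] gives
$$\sum_{\tau_1=0}z^l=\operatorname{Tr}\frac1{2\pi i}\oint z^l\,\mathcal T^{-1}\partial_z\mathcal T\,dz .$$
On $|z|=3/2$ we have $\mathcal T^{-1}=g^{-1}P_-h_1^{-1}$. Hence $\mathcal T^{-1}\partial_z\mathcal T=g^{-1}P_-g\,\zeta$, where $\zeta=h_2^{-1}\partial_zh_2$. We may subtract $P_-\zeta$, which is holomorphic for $|z|<2$.

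The operator $g^{-1}P_-g-P_-$ has image in $H_-$ and the smooth kernel
$$-\frac1{2\pi i}\,\frac{g(w)^{-1}g(w')-1}{w'-w}\,dw'.$$
Integrating along the diagonal gives
$$\sum_{\tau_1=0}z^l=\frac1{4\pi^2}\int_{\mathbb T}z^l\operatorname{tr}\big(\gamma_w(\theta_z+\gamma_z)\big)\,dz\wedge dw .$$

Each of the following integrates to zero against $z^l\,dz\wedge dw$:

* $\operatorname{tr}(\gamma_z\gamma_w)$, which is holomorphic for $|w|>1$ and is $O(w^{-3})$;
* $\operatorname{tr}(\theta_z\theta_w)$, which is holomorphic on $U_1$;
* $\operatorname{tr}((\theta+\gamma)_z(\theta+\gamma)_w)=\operatorname{tr}(\partial_zh_2\,h_2^{-1}\partial_wh_2\,h_2^{-1})$, which is holomorphic on $U_2$.

So $\operatorname{tr}(\theta_z\gamma_w)$ and $\operatorname{tr}(\theta_w\gamma_z)$ have opposite integrals, and (3.2) follows. ∎

**Corollary 6.** Suppose (U1) and (U2) hold, where the limit cycle may have real coefficients. If normal frames converge on $U_1$ and $U_2$, then the $m_l$ converge to those of the limit.

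*Proof.* Let $\mathbf G$ be the Green operator of $X$. Take as potentials $\bar\partial^*\mathbf G\Theta(p_i)$ plus convergent local primitives of the harmonic parts. They converge smoothly near $\bar U$. The operator $R$ gives convergent lifts, and Proposition 5 applies. ∎

**Lemma 7 (pole bounds).** In Proposition 5, suppose that $C=0$ and that the coefficients of $\varpi$ are negative series. Then:

1. $(e_j,b_j)$ extends to $D\setminus\{\tau_j=0\}$.
2. If $(h_j,\beta_j)$ is the transition to it from any local lifted frame, then $\tau_jh_j^{\pm1}$ and $\tau_j^3\beta_j$ are holomorphic.
3. $\tau_1\tau_2g^{\pm1}$ and $(\tau_1\tau_2)^3\varpi$ are holomorphic on $D$.

*Proof.* The assertions about $h_j$ and $g$ follow from Lemma 4. Hence $\tau_j^3\,dh_j\,h_j^{-1}$ is holomorphic. By (3.1), the condition that $\tau_j^3\beta_j$ be holomorphic is therefore independent of the local lifted frame.

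The lifts of $e_j$ satisfying this condition form a torsor under $\tau_j^{-3}\Omega^2$ on $D\setminus\operatorname{Sing}E$. As $\operatorname{Sing}E$ has codimension at least 3, Scheja's theorem gives $H^1(D\setminus\operatorname{Sing}E,\mathcal O)=0$. So global such lifts $b'_j$ exist. Their transition form is
$$\varpi'=\beta_2-\beta_1-\operatorname{tr}(dh_1\,h_1^{-1}\wedge dh_2\,h_2^{-1}),$$
so $(\tau_1\tau_2)^3\varpi'$ is holomorphic on $D$.

Weierstrass division by $\tau_1^3$ and $\tau_2^3$ writes $\varpi'=\phi_1/\tau_1^3+\phi_2/\tau_2^3+\varpi''$, with $\phi_j$ holomorphic and $\varpi''$ negative. Absorb the first two terms into $b'_1$ and $b'_2$. Then
$$\varpi-\varpi''=(b_2-b'_2)-(b_1-b'_1).$$
The left side is negative, while the right side contains no negative monomial. So both vanish. The forms $b_j-b'_j$ thus glue on $U$ and extend holomorphically to $D$. ∎

## 4. Compactness

**Proposition 8.** $\widehat M$ is compact and metrizable.

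*Proof.* Let $F^0$ be the trace-free curvature; the trace is a fixed form. We have
$$(n-2)!\,|F^0|^2\,\mathrm{vol}=\operatorname{tr}(F^0\wedge F^0)\wedge\omega^{n-2}.\tag{4.1}$$
So in any sequence $(E_i,C_i)$ the energies and the volumes of the $C_i$ are bounded. By Bishop's theorem the $C_i$ subconverge. It remains to treat the connections $A_i$.

They are stationary, as in [Ti, §5]. Indeed, under a flow of $X$ the identity (4.1) persists to first order, and the integral of its right side is constant because $\operatorname{tr}(F^0\wedge F^0)$ is a closed current. So Price's monotonicity formula and the small-energy regularity theorem [TT] apply. There is no topological obstacle to using [TT]: locally, $r-1$ general sections show that $E_i$ is smoothly trivial off complex codimension 2.

Along a subsequence, the energy measures converge. The $A_i$ converge smoothly off a closed set $\Sigma$ of finite $\mathcal H^{2n-4}$-measure, on which the limit measure has density at least some $\varepsilon_0>0$. By [BS], the limit $A$ is the Hermitian–Einstein connection of a polystable reflexive sheaf $E$, and it is smooth off $\operatorname{Sing}E$.

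Passing to a further subsequence, put $\Xi=\lim\Theta(E_i,0)-\Theta(E,0)$. This is a closed current of finite mass supported on $\Sigma$. Hence it is rectifiable with real multiplicities [AK, §8]. It has type $(2,2)$, so its tangent planes are complex. Its trace measure is nonnegative by (4.1) and Fatou's lemma. Thus $\Xi$ is positive.

The Lelong numbers of $\Xi$ have a positive lower bound on $\Sigma\setminus\operatorname{Sing}E$. By Siu's theorem [Si], $\Sigma$ lies in an analytic set of codimension at least 2. Therefore $\Xi=8\pi^2\sum\lambda_j[V_j]$ is a finite sum, and $\Sigma\subset\operatorname{Sing}E\cup\bigcup V_j$.

Take a small good scale transverse to $V_j$ at a general point. Lemma 1 and normalization give convergent normal frames. Corollary 6 with $l=0$ gives $\deg\tau_1(E_i)\to\deg\tau_1(E)+\lambda_j$. So $\lambda_j$ is an integer, which proves sequential compactness.

Limits are unique, since two limit connections are isomorphic off their singular sets and (U2) then determines the cycle. The topology is second countable: use countably many compact sets, and countable dense sets of connections and currents. The proposition follows. ∎

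## 5. Families

A *family* over a complex manifold $S$ is an ideal bundle $(\mathcal F,\mathcal C)$ on $X\times S$ such that $Z(\mathcal F,\mathcal C)$ meets each $X_s=X\times\{s\}$ in codimension at least 2. Its *fibre* $(E_s,C_s)$ is
$$E_s=(\mathcal F|_{X_s})^{**},\qquad C_s=\mathcal C\cdot X_s+C'_s.$$
Here $C'_s$ is the codimension 2 cycle of the cone of $\mathcal F\otimes^L\mathcal O_{X_s}\to E_s$, that is, the alternating sum of the cycles of its cohomology sheaves. The class $\mathrm{ch}_2(E_s)-[C_s]$ is locally constant.

A flat family $\mathcal G$ of torsion-free sheaves gives the family $(\mathcal G^{**},[\mathcal G^{**}/\mathcal G])$. By additivity and Serre's Tor formula, its fibres are $(\mathcal G_s^{**},[\mathcal G_s^{**}/\mathcal G_s])$.

**Lemma 9.**

1. Given normal frames of $\mathcal F$ on an adapted scale $D\times S$, the function $m_l(t)$ of $(E_s,C_s)$ is holomorphic in $(t,s)$.
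2. $C'_s$ is effective, and $Z(E_s,C_s)=Z(\mathcal F,\mathcal C)\cap X_s$.

*Proof.* (1) The polynomial $\tau_1(z,t,s)$ of $\mathcal F$ defines the determinant divisor of the perfect complex $R\pi_*\tilde{\mathcal F}(0,-1)$. This divisor is additive and commutes with derived base change [KM]. Restricting to $s$ and to general $t$ gives
$$\operatorname{div}\tau_1(\cdot,\cdot,s)=\operatorname{div}\tau_1(E_s)+\pi_*C'_s.\tag{5.1}$$
So $m_l$ of the fibre is the restriction of $m_l$ of $(\mathcal F,\mathcal C)$.

(2) Suppose $E_s$ is free near $y$. Take a small scale at $y$ adapted to $\operatorname{Sing}\mathcal F\cap X_s$. Shrinking $S$, extend one frame of $E_s$ to both $U_1\times S$ and $U_2\times S$, and normalize. Then $\tau_1(E_s)=1$, so $\pi_*C'_s\ge0$ by (5.1). Taking $y$ general in each component shows that $C'_s\ge0$.

If moreover $y\notin|C'_s|$, then (5.1) gives $\tau_1=1$. So $\mathcal F$ is free near $(y,s)$ by Lemma 4. The other inclusion is clear. ∎

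**Lemma 10.** Semistability of $E_s$ is an open condition.

*Proof.* Suppose $s_i\to s_0$ and each $E_{s_i}$ has a destabilizing quotient of rank $k$, with determinant $L_i$. We get nonzero maps $\sigma_i:\Lambda^k\mathcal F|_{X_{s_i}}\to L_i$.

Cover $X$ by finitely many balls $B'_\alpha\Subset B_\alpha$. Choose a tuple $v_\alpha$ of generators of $\Lambda^k\mathcal F$ near $\bar B_\alpha\times\{s_0\}$. On overlaps, $|\sigma_i(v_\alpha)|$ and $|\sigma_i(v_\beta)|$ are uniformly comparable.

Choose smooth functions $\rho_\alpha$ that vanish on $B'_\alpha$ and are sufficiently negative near $\partial B_\alpha$. Then $\max_\alpha(\log|\sigma_i(v_\alpha)|+\rho_\alpha)$ defines a singular metric on $L_i$ whose curvature is bounded below independently of $i$. As $\deg L_i$ is bounded above, the classes $c_1(L_i)$ are bounded. So we may assume $L_i\to L$ in a compact component of $\operatorname{Pic}X$.

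Rescale so that $\max_\alpha\sup_{B'_\alpha}|\sigma_i(v_\alpha)|=1$. By comparability and Montel's theorem, a subsequence converges to a nonzero map $\Lambda^k\mathcal F|_{X_{s_0}}\to L$. This map is generically decomposable. It defines a rank $k$ quotient of $E_{s_0}$ of degree at most $\deg L=\deg L_i$. So $E_{s_0}$ is not semistable. ∎

Call a family *semistable* if its fibres are semistable with invariants $(r,\mathcal D,c)$.

## 6. Finite dimensionality

In this section $i$ ranges over a set with an ultrafilter. Limits are taken along it, and statements about $i$ are meant for almost all $i$.

**Theorem 11.** For any points $p_i\in\widehat M$, there are a semistable family over a manifold and convergent points $s_i$ of its base such that the fibre at $s_i$ is $p_i$.

By Proposition 8, $p_i=(E_i,C_i)$ has a limit $(E_\infty,C_\infty)$. Put $Z=Z(E_\infty,C_\infty)$ and fix the identifications in (U1). Cycles of bounded volume form a compact complex space [Ba, Fu]. So the $C_i$ converge and their class is constant. Therefore
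$$\Theta(E_i,0)=\kappa+\bar\partial H_i,\qquad H_i=\bar\partial^*\mathbf G\,\Theta(E_i,0),$$
where $\kappa$ is a fixed harmonic form. The $H_i$ converge smoothly on compact subsets of $X\setminus Z$.

A *convergent frame* on an open subset of $X\setminus Z$ is a locally smoothly convergent family of lifted frames $(e_i,b_i)$ of $(E_i,0)$. The potentials are $H_i+\eta$, where $\eta$ is a smooth local $\bar\partial$-primitive of $\kappa$ independent of $i$. Transitions $(g_i,\varpi_i)$ are defined as before and obey (3.1). If the two frames use different $\eta$, it is $\varpi_i-\varpi_\infty$ that is holomorphic.

### Analytic dependence

Let $x_i\to0$ in a Banach space. A family $y_i$ in a Banach space is *$x$-analytic* if $y_i=\Phi(x_i)$ for some holomorphic germ $\Phi$ at 0.

Let $\phi_i\to\phi_\infty$ be functions or forms with $\phi_i-\phi_\infty$ holomorphic. We call them $x$-analytic if they are so locally in $L^2$. By the Bergman projection and a partition of unity, they are then $x$-analytic in every $C^k$ norm on compact sets. The property is preserved by algebraic operations, derivatives and Cauchy integrals.

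An *$x$-structure* is a maximal atlas of convergent frames with $x$-analytic transitions. The $x$-structures form a sheaf of sets on $X\setminus Z$.

**Lemma 12.** Let $L\subset X\setminus Z$ be a closed polydisc or a set $\bar U_j$. There is a convergent frame near $L$ with any prescribed $\eta$ and limit. If an $x$-structure is given near $L$, the frame can be chosen in it.

*Proof.* Work on a small pseudoconvex neighbourhood of $L$. For the first claim, apply Lemma 1 to $e_\infty$, viewed as a smooth frame of $E_i$, and solve for $b_i$ using $R$.

For the second, take frames $(e_{\mu,i},b_{\mu,i})$ of the structure covering $L$, and a partition of unity $\chi_\mu$. Changing them by matrices independent of $i$, assume $e_{\mu,\infty}=e_\infty$. For the smooth frame $\sum\chi_\mu e_{\mu,i}$, the form $\alpha_i$ of Lemma 1 tends to 0 and is $x$-analytic. So Lemma 1 gives a holomorphic frame $e_i=e_{\mu,i}g_{\mu,i}$ with $g_{\mu,i}$ $x$-analytic.

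Let $b'_{\mu,i}$ be the local lift of $e_i$ with transition $(g_{\mu,i},0)$. The differences $b'_{\mu,i}-b'_{\nu,i}$ are $x$-analytic by (3.1). Put $b'_i=\sum\chi_\mu b'_{\mu,i}$. Then
$$\rho_i=\bar\partial b'_i-cs(e_i)+H_i+\eta$$
is $\bar\partial$-closed and $x$-analytic. Take $b_i=b'_i-R\rho_i$. In both cases, adding a fixed holomorphic form adjusts the limit. ∎

### Proof of Theorem 11

**Step 1: $x$-structures satisfy (I).** By Lemma 12, choose a frame near $\bar P$ in each of the two structures. Their transition is $x$-analytic near $bP$. By Cauchy's formula it is $x$-analytic on $P$.

**Step 2: $x$-structures satisfy (E) in scales good for $E_\infty$.** Take frames of the structure near $\bar U_1$ and $\bar U_2$. Use a common $\eta$ defined near $\bar D$, and as limits the frames in the definition of a good scale.

Normalize them. Then absorb into $b_1$ and $b_2$ the parts of the Laurent series of $\varpi$ that are holomorphic on $U_1$ and on $U_2$, so that $\varpi$ becomes negative. Both operations are holomorphic in the transition, so the frames stay in the structure.

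By Proposition 5 the power sums $m_{l,i}$ are $x$-analytic. In particular the integer $\deg\tau_{1,i}$ is constant. By Newton's identities $\tau_{1,i}$ is $x$-analytic, and likewise $\tau_{2,i}$. By Lemma 7(3) and Cauchy's formula,
$$\tau_{1,i}\tau_{2,i}\,g_i^{\pm1}\quad\text{and}\quad(\tau_{1,i}\tau_{2,i})^3\varpi_i$$
are $x$-analytic on all of $D$.

The extended frames $(e_{j,i},b_{j,i})$ converge off $Z\cup\{\tau_{j,\infty}=0\}$. To see this, compare them with a convergent frame near a polydisc from (2.1), and apply Cauchy's formula to the holomorphic quantities in Lemma 7(2). So they define an $x$-structure on $D\setminus(Z\cup Y)$, where $Y=\{\tau_{1,\infty}=\tau_{2,\infty}=0\}$ has codimension at least 2.

Now let $y\in Y\setminus Z$. Repeat the construction in a scale $D^y\Subset D\setminus Z$ centred at $y$ and adapted to $Y$, using a single frame of $E_\infty$ near $\bar D^y$ for both limits. Then $E_\infty$ has no jumping lines in $D^y$. Proposition 5, applied to $E_i$ and to $E_\infty$, shows that $\tau_{j,i}=1$ there. So we obtain a convergent frame on all of $D^y$. By Step 1 and (2.1), these frames are compatible with the structure off $Y$ and with each other. This proves (E).

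**Step 3: a fixed point equation.** Cover $X$ by good scales, and take $K$ and a net as in §2. These choices do not depend on $x$. Choose convergent frames near each $\bar P_\nu$. Record their transitions by
$$\big(g_{\mu\nu,\infty}^{-1}g_{\mu\nu,i}-1,\ \varpi_{\mu\nu,i}-\varpi_{\mu\nu,\infty}\big)\in\mathbf C^1,$$
where
$$\mathbf C^k=C^k_{n+3}(\mathcal End\,E_\infty)\oplus C^k_{n+2}(\Omega^2).$$

A small $v=(u,\beta)\in\mathbf C^0$ changes the frames by $(1+u_\nu,\beta_\nu)$. By (3.1), its effect is a holomorphic map $(y,v)\mapsto y\cdot v$, defined near zero in $\mathbf C^1\times\mathbf C^0$. On the boxes, which are maximally totally real, holomorphic derivatives are computed from tangential ones. The derivative of this map in $v$ at zero is triangular, with diagonal $\delta$.

Let $\lambda\in\ker\delta$ and $y$ be small. By Lemma 3 and the implicit function theorem, there is a unique small $v\perp\ker\delta$ such that
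$$\Pi(y,\lambda):=y\cdot(\lambda+v)\in(\operatorname{im}\delta)^\perp .$$
The map $\Pi$ is holomorphic. Change our frames in this way, with $\lambda=0$, and **define** $x_i\to0$ to be the resulting cochain.

Because $x_i$ records the transitions on the balls, these frames define an $x$-structure on $\Omega\supset K$. By Steps 1 and 2 and Lemma 2, there is an $x$-structure on all of $X\setminus Z$.

By Lemma 12 this structure contains frames near each $\bar P_\nu$, with the same forms $\eta$ and the same limits as before. Their cochain $y_i$ is $x$-analytic in every Sobolev norm. By Rellich's lemma, $y_i=\Phi(x_i)$ with $d\Phi(0)$ compact.

The two systems of frames differ by elements of $\mathbf C^0$ tending to zero. Let $\lambda_i$ be their components in $\ker\delta$. Uniqueness gives
$$x_i=\Pi(\Phi(x_i),\lambda_i).$$
The map $(x,\lambda)\mapsto x-\Pi(\Phi(x),\lambda)$ has Fredholm derivative at 0. So near 0 its zero set lies in a finite-dimensional complex submanifold. Hence $x_i$ is $s$-analytic for some $s_i\to0$ in $\mathbb C^m$.

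Choose $m$ minimal. Then **no nonzero holomorphic germ at 0 vanishes at almost all $s_i$**. Otherwise we could resolve its zero set and lift the $s_i$. The lifts would converge by properness, and $m$ would decrease. Consequently, $s$-analytic families of holomorphic functions near $y\in X$ are the same as holomorphic germs at $(y,0)\in X\times\mathbb C^m$.

**Step 4: the family.** Apply Step 2 to the global structure in each $D_\alpha$. For $a=(\alpha,j)$ we get polynomials $\tau_a$ and meromorphic frames $e_a$. By Step 1, these frames belong to the structure wherever they converge.

Write $e_b=e_ag_{ab}$ for $b=(\beta,k)$. By Lemma 4, $\tau_a\tau_bg_{ab}$ is holomorphic on $D_\alpha\cap D_\beta$. It is $s$-analytic off $Z\cup Y_\alpha\cup Y_\beta$, hence everywhere by (2.1) and Cauchy's formula.

So for a small ball $S\subset\mathbb C^m$, the $\tau_a$ and $g_{ab}$ are defined over $S$ on the cover $D'_\alpha$, and satisfy the cocycle identities. On $D'_\alpha\times S$, let $\mathcal F_\alpha$ be the reflexive hull of the sheaf of meromorphic vectors generated by the columns of $\tau_1I$ and $\tau_2g$. It is free with frame $e_j$ where $\tau_j\neq0$.

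The $g_{ab}$ identify the $\mathcal F_\alpha$ off codimension 2, hence everywhere. We obtain a family $(\mathcal F,0)$ with $E_{s_i}\cong E_i$ and with $E_\infty$ as the sheaf over $s=0$.

Since $\operatorname{Sing}\mathcal F$ has codimension at least 3, $C'_s=0$ off a proper analytic subset of $S$. So $C'_{s_i}=0$. The determinant equals $\mathcal D$ at the $s_i$, hence everywhere. By Lemma 10 we may shrink $S$ so that all $E_s$ are semistable.

Finally, lift the $C_i$ to a resolution of the cycle space. Take the product of $S$ with a connected neighbourhood of their limit, and add the universal cycle. ∎

## 7. Functions that separate points

Fix $p_0=(E_0,C_0)\in\widehat M$ and an analytic set $Z\supset Z(p_0)$ of codimension at least 2. Cover $X$ by finitely many scales adapted to $Z$ and good for $E_0$.

Cycles occurring in $\widehat M$ have bounded volume. So those that miss $\bar U$ have degree at most some $k_0$ over $T$. To each scale, add its images under $k_0$ distinct small nonzero shears $z\mapsto z+\lambda w$. Choose $K$ and a net, and write $C^k=C^k_{n+3}(\mathcal End\,E_0)$.

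The algebra $\mathfrak a=\operatorname{End}E_0$ is a product of matrix algebras. By (2.2) it equals $\ker\delta$. Let $G$ be its group of units and $G_u$ its unitary group. Choose inner products on $C^k$ invariant under left and right multiplication by $G_u$. Then $N=(\operatorname{im}\delta)^\perp$ is an $\mathfrak a$-bimodule.

Suppose $Z(E,C)$ misses every $\bar P_\nu$. Isomorphisms $\phi_\nu:E_0\to E$ over $\bar P_\nu$, with the regularity of elements of $C^0$, define $\xi\in C^1$ by $\phi_\mu^{-1}\phi_\nu=1+\xi_{\mu\nu}$. Call $\phi$ a *marking* if $\xi\in N$ and $\|\xi\|<\epsilon$, for a fixed small $\epsilon$.

As in Step 3, any small $\xi$ is moved into $N$ by a unique small change $\phi_\nu\mapsto\phi_\nu(1+v_\nu)$ with $v\perp\mathfrak a$. This *gauge fixing* is holomorphic and $G_u$-equivariant.

**Lemma 13.** For marked $E$ and $E'$, we have $\operatorname{Hom}(E,E')=\{a\in\mathfrak a:a\xi=\xi'a\}$.

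*Proof.* A homomorphism gives $u\in C^0$ with $\delta u=u_\mu\xi-\xi'u_\nu$. Write $u=a+v$ with $a\in\mathfrak a$ and $v\perp\mathfrak a$. Since $a\xi-\xi'a\in N$, projecting onto $\operatorname{im}\delta$ gives $\|v\|\lesssim\epsilon\|v\|$. So $v=0$. The converse follows from (2.2). ∎

A marking determines normal frames in each scale. Namely, with a fixed partition of unity, apply $\sum\chi_\nu\phi_\nu$ to the chosen frames of $E_0$, then apply Lemma 1, then normalize. Put
$$\bar m_l(t)=\int_{G_u}m_l(t;E,C,\phi k)\,dk .$$
Let $\mathcal A$ consist of the continuous conjugation-invariant polynomials in $\xi\in N$, together with the $\bar m_l(t)$ for all scales, all $l$ and all $t$. Call an ideal bundle *near* if it admits a marking. The point $p_0$ is near, with $\xi=0$.

**Proposition 14.**

1. The functions in $\mathcal A$ do not depend on the marking.
2. In a family, nearness is open and these functions are holomorphic.
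3. On $\widehat M$, nearness is open and these functions are continuous.
4. If $E$ is semistable and $\operatorname{gr}(E,C)$ has a marking with cochain $\xi$, then $(E,C)$ has markings with cochains tending to $\xi$. The functions take the same values on both.
5. The functions separate the near points of $\widehat M$.

*Proof.* (1) By Lemma 13, two markings differ by an automorphism of $E$ and an element of $G$. This settles the case of the polynomials.

The set $G_\xi=\{\gamma\in G:\|\gamma^{-1}\xi\gamma\|<\epsilon\}$ is connected, by polar decomposition and the convexity of $\|e^{-ua}\xi e^{ua}\|^2$ in $u\in\mathbb R$ for Hermitian $a$. By Lemma 9, $\bar m_l(t)$ computed with $\phi\gamma$ is holomorphic in $\gamma\in G_\xi$. It is constant on $G_u$, which is maximally totally real. So it is constant.

(2) Suppose the fibre at $s_0$ is marked. By Lemma 9(2), $Z(\mathcal F,\mathcal C)$ misses each $\bar P_\nu\times\{s_0\}$. Extend the marking holomorphically in $s$, fix the gauge, and apply Lemma 9(1).

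(3) Let $p_i\to p$ with $p$ marked. Lemma 1 gives isomorphisms $E\to E_i$ near each $\bar P_\nu$ tending to the identity. After gauge fixing, they give markings of $p_i$ converging to that of $p$. Now use Corollary 6. The averages converge because $|m_l|\le m_0$, and the integer $m_0$ is constant on $G_u$.

(4) The Rees construction of the Jordan–Hölder filtration gives a family over $\mathbb C$ with fibre $(E,C)$ for $s\ne0$ and $\operatorname{gr}(E,C)$ for $s=0$. Apply (2) and its proof.

(5) Each $\xi$ lies in a finite-dimensional sub-bimodule of $N$, onto which $N$ projects equivariantly. So $\xi$ is a representation of a finite quiver. Its subrepresentations are the images of idempotents $a\in\mathfrak a$ with $(1-a)\xi a=0$.

We claim that $\xi$ is semisimple if $E$ is polystable. For such an idempotent, the $\phi_\nu(aE_0)$ glue to a subbundle of $E|_\Omega$. By (2.2) it extends to a saturated subsheaf $E'\subset E$. Near $K$, the map $\sum\chi_\nu\phi_\nu$ is a smooth isomorphism $aE_0\to E'$. Since $K$ carries $H_2(X,\mathbb R)$, the sheaves $E'$ and $aE_0$ have the same real $c_1$.

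Hence $E'$ has the same slope as $E$, so it is a direct summand. By Lemma 13, the projector onto $E'$ splits the subrepresentation. This proves the claim. (Here we use that the degree is topological, which fails on class VII surfaces.)

Invariant polynomials separate semisimple representations [LP]. So two near points with the same values have isomorphic sheaves $E$.

Now use the same marking for both. Equality of the $\bar m_l$ says that on each slice $t=\text{const}$, the two cycles have the same sums $\sum(z+\lambda w)^l$ for $k_0+1$ values of $\lambda$. So their moments of degree at most $k_0$ agree. These moments determine a cycle of at most $k_0$ points. Hence the cycles are equal. ∎

**Proposition 15.** For a semistable family, the map $q(s)=\operatorname{gr}(E_s,C_s)$ is continuous.

*Proof.* Let $s_i\to s_*$ and put $p_0=(E_0,C_0)=q(s_*)$. By compactness we may assume $q(s_i)\to p_1=(E_1,C_1)$. We must show that $p_0=p_1$.

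Take $Z=Z(p_0)\cup Z(p_1)$, and use one net for $E_0$, $E_1$ and $E_0\oplus E_1$. By parts (4) and (2) of Proposition 14, $E_{s_i}$ has markings relative to $E_0$ with cochains tending to 0. By parts (3) and (4), the same holds relative to $E_1$.

Add these two markings and fix the gauge relative to the polystable sheaf $E_0\oplus E_1$. By equivariance under $\operatorname{diag}(1,-1)$, the result is a block diagonal marking of $E_{s_i}\oplus E_{s_i}$. By Lemma 13, the automorphism exchanging the two summands is an invertible, block off-diagonal element of $\operatorname{End}(E_0\oplus E_1)$. So $E_0\cong E_1$.

Thus $p_1$ is near. For $f\in\mathcal A$, Proposition 14 gives
$$f(p_0)=f(E_{s_*},C_{s_*})=\lim f(E_{s_i},C_{s_i})=\lim f(q(s_i))=f(p_1).$$
By part (5), $p_0=p_1$. ∎

## 8. Proofs of the theorems

### Proof of Theorem A

**One family covers $\widehat M$.** Consider the subsets of $\widehat M$ whose points all occur as fibres of one semistable family over a compact subset of its base. By Theorem 11, every ultrafilter on $\widehat M$ contains such a subset. So finitely many of them cover $\widehat M$; otherwise their complements would lie in an ultrafilter.

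Taking a disjoint union, we get a semistable family $(\mathcal F,\mathcal C)$ over a manifold $S$, and a compact set $L\subset S$, such that every point of $\widehat M$ is a fibre over $L$. Let $q:S\to\widehat M$ be the map of Proposition 15.

**The weakly normal structure.** Let $\mathcal O^w$ be the sheaf of continuous functions on $\widehat M$ whose pullbacks to all semistable families are holomorphic. The functions in $\mathcal A$ are sections of it on a neighbourhood $W$ of $p_0$.

We use Kuhlmann's theorem [Ku]. It says that a holomorphic map $h$ of reduced complex spaces has analytic image if, for each compact set $B$ in the target, $B\cap\operatorname{im}h$ is the image of a compact set.

Take an open set $W'$ with $p_0\in W'\Subset W$. The equations $f(q(s))=f(q(s'))$, for $f\in\mathcal A$, define an analytic subset of $(q^{-1}W)^2$. Near the compact set $(L\cap q^{-1}\bar W')^2$, finitely many of them suffice. So finitely many elements of $\mathcal A$ give an injective map $f:\bar W'\to\mathbb C^k$.

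Put $V=\mathbb C^k\setminus f(\partial W')$. Then $f:W'\to V$ is a closed topological embedding. Since $q(L)=\widehat M$, Kuhlmann's theorem applies to $f\circ q:q^{-1}W'\to V$. So $Y=f(W')$ is analytic.

For a local section $\psi$ of $\mathcal O^w$, the same argument applied to $(f,\psi)$ shows that the graph of $\psi$ over $Y$ is analytic. Conversely, a continuous function on an open subset of $Y$ with analytic graph pulls back holomorphically to any manifold. Thus $(W',\mathcal O^w)$ is the weak normalization of $Y$, and $(\widehat M,\mathcal O^w)$ is a compact complex space.

**The boundary is analytic.** Let $S'\subset S$ be the projection of $Z(\mathcal F,\mathcal C)$, which is analytic. If $\operatorname{gr}(E,C)\in M^{\rm pst}$, then $Z(E,C)=\emptyset$, by Lemma 9(2) applied to the Rees family. Using Lemma 9(2) again,
$$\widehat M\setminus M^{\rm pst}=q(S')=q(S'\cap L).$$
This set is analytic by Kuhlmann's theorem.

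By Lemma 13, a marked polystable sheaf is stable exactly when $\xi$ is simple. The non-simple representations are cut out by invariant polynomials [LP]. So $\widehat M\setminus M$ is analytic too.

**The structure along $M$.** The functions in $\mathcal A$ are holomorphic on $M\cap W$ for its usual reduced structure. Indeed, the proof of Proposition 14(2) applies to a family of vector bundles over any reduced base.

Their differentials separate Zariski tangent vectors. By Luna's slice theorem, the invariant-theoretic quotient is a principal $G/\mathbb C^*$-bundle near a simple representation. So if all the differentials kill a tangent vector, the corresponding $\dot\xi$ is tangent to the orbit. The associated self-extension of $E$ then splits on $\Omega$, and hence on $X$ by (2.2). So the tangent vector is zero.

Define $\mathcal O\subset\mathcal O^w$ to be the sheaf of sections whose restriction to $M$ is holomorphic for the usual reduced structure. Identify $W'$ with $Y$. Then $\mathcal O^w$ is a coherent $\mathcal O_Y$-algebra. The subalgebra $\mathcal B$ generated by $\mathcal A$ is coherent, since it is generated as a module by global sections.

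On $M\cap W'$ we have $\mathcal B=\mathcal O_M$, by the preceding paragraphs and Nakayama's lemma. So $\mathcal O/\mathcal B$ is the subsheaf of $\mathcal O^w/\mathcal B$ of sections supported on the analytic set $W'\setminus M$. This subsheaf is coherent.

Hence $\mathcal O$ is a coherent $\mathcal O_Y$-algebra with local stalks, and $(W',\mathcal O)$ is its analytic spectrum. The definition of $\mathcal O$ involves no choices. This proves (1).

For (2), pull the family back to a resolution of the base. There the map is holomorphic, by §5, Proposition 15 and the definition of $\mathcal O^w$. It descends continuously, and hence holomorphically by weak normality.

For (3), the moduli spaces in question are unions of connected components of the Zariski open sets $M$ and $M^{\rm pst}$. So their closures are unions of irreducible components of $\widehat M$. ∎

### Proof of Theorem B

Consider the sheaf $\mathcal F$ from Step 4 of Theorem 11. Off a proper analytic subset of $S$ it is flat with reflexive fibres, and almost all $s_i$ avoid that subset. Hironaka's flattening theorem [Hi] gives a proper modification of $S$ near 0 over which the strict transform of $\mathcal F$ is flat.

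The lifts of the $s_i$ converge along the ultrafilter, and their fibres are the $E_i$. The strict transform agrees with the pullback of $\mathcal F$ wherever $\mathcal F$ is locally free. This proves (2).

The ultrafilter covering argument above now shows that all sheaves occurring in $\widehat M$ lie in one flat family over a compact subset of its base. In (1), twisting by the compact divisible group $\operatorname{Pic}^0X$ reduces us to a fixed determinant. The bound on $c_2$ bounds the energy by (4.1), which leaves finitely many values of $\mathrm{ch}_2$. So finitely many spaces $\widehat M$ suffice. ∎

## References

* [AK] L. Ambrosio, B. Kirchheim, *Currents in metric spaces*, Acta Math. 185 (2000).
* [BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.
* [Ba] D. Barlet, *Espace analytique réduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie*, Lecture Notes in Math. 482, 1975.
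* [BuS] N. Buchdahl, G. Schumacher, *Polystable bundles and representations of their automorphisms*, Complex Manifolds 9 (2022).
* [BTT1] N. Buchdahl, A. Teleman, M. Toma, *A continuity theorem for families of sheaves on complex surfaces*, arXiv:1612.09451.
* [BTT2] N. Buchdahl, A. Teleman, M. Toma, *On the Donaldson–Uhlenbeck compactification of instanton moduli spaces on class VII surfaces*, arXiv:1701.03339.
* [CS] X. Chen, S. Sun, *Analytic tangent cones of admissible Hermitian–Yang–Mills connections*, arXiv:1806.11247.
* [CW] X. Chen, R. Wentworth, *Compactness for Ω-Yang–Mills connections*, arXiv:2106.09131.
* [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
* [Fu] A. Fujiki, *Closedness of the Douady spaces of compact Kähler spaces*, Publ. RIMS 14 (1978).
* [GS] I. Gohberg, E. Sigal, *An operator generalization of the logarithmic residue theorem and the theorem of Rouché*, Math. USSR Sbornik 13 (1971).
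* [GSTW] D. Greb, B. Sibley, M. Toma, R. Wentworth, *Complex algebraic compactifications of the moduli space of Hermitian–Yang–Mills connections on a projective manifold*, Geom. Topol. 25 (2021).
* [Hi] H. Hironaka, *Flattening theorem in complex-analytic geometry*, Amer. J. Math. 97 (1975).
* [KM] F. Knudsen, D. Mumford, *The projectivity of the moduli space of stable curves I*, Math. Scand. 39 (1976).
* [Ku] N. Kuhlmann, *Über holomorphe Abbildungen komplexer Räume*, Arch. Math. 15 (1964). See also H. Whitney, *Complex Analytic Varieties*, Ch. 5.
* [LP] L. Le Bruyn, C. Procesi, *Semisimple representations of quivers*, Trans. AMS 317 (1990).
* [Li] J. Li, *Algebraic geometric interpretation of Donaldson's polynomial invariants*, J. Differential Geom. 37 (1993).
* [Si] Y.-T. Siu, *Analyticity of sets associated to Lelong numbers and the extension of closed positive currents*, Invent. Math. 27 (1974).
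* [TT] T. Tao, G. Tian, *A singularity removal theorem for Yang–Mills fields in higher dimensions*, J. Amer. Math. Soc. 17 (2004).
* [Ti] G. Tian, *Gauge theory and calibrated geometry, I*, Ann. of Math. 151 (2000).
* [Zh] K. Zhou, *Algebraic limits of Hermitian–Yang–Mills connections on Kähler surfaces*, arXiv:2610.01221.
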